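\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ka}{\overline{\kappa}}
\newcommand{\kb}{\underline{\kappa}}
\newcommand{\step}[2]{\smallskip\noindent$\bullet$~\textsc{Step #1. }\textit{#2. }}

\title{\textbf{Optimal Global Harnack Estimates\\ for the Fast Diffusion Equation\\ near the Sobolev Exponent}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

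\begin{abstract}
We consider the Cauchy-Dirichlet problem for $u_t=\Delta u^m$ on a smooth bounded domain of $\RR^N$, with $0<m\le m_s=\frac{N-2}{N+2}$. We find the optimal Global Harnack Principle, up to the boundary and up to the extinction time, for $m=m_s$ and for all $m$ in a left neighbourhood of $m_s$ that depends only on $N$. Below $m_s$ the rates are given by the anomalous exponents of King's self-similar solution. At $m_s$ they differ from the separable rate by the factors $|\log(T-t)|^{\pm1/2}$. The estimates hold for every bounded solution, with no assumption on symmetry, energy, or the shape of the domain. For every $m<m_s$ we also improve both exponents in the estimate of Bonforte and Figalli, and we show that exponents better than the anomalous ones are impossible.
\end{abstract}

\noindent\textbf{Keywords.} Fast diffusion, Global Harnack Principle, extinction rates, anomalous exponents, Yamabe flow, moving spheres.\\
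\textsc{Mathematics Subject Classification.} 35K55, 35K67, 35B40, 35B45.

\section{Introduction}
Let $\Omega\subset\RR^N$, $N\ge3$, be a smooth bounded domain and let $m\in(0,1)$. We study the problem
\begin{equation}\label{CDP}\tag{CDP}
\left\{\begin{array}{ll}
u_t=\Delta u^m&\mbox{in }(0,\infty)\times\Omega,\\
u=0&\mbox{on }(0,\infty)\times\partial\Omega,\\
u(0,\cdot)=u_0\ge0&\mbox{in }\Omega.
\end{array}\right.
\end{equation}
By a \emph{solution} we mean a nontrivial weak dual solution, in the sense of \cite{BF}, which is bounded for positive times. When $m\le m_s:=\frac{N-2}{N+2}$ this covers all data $u_0\in L^p(\Omega)$ with $p>p_c:=\frac{N(1-m)}2$. Every solution vanishes at a finite time $T$. If $\Phi_1$ is the first Dirichlet eigenfunction of $\Omega$, a Global Harnack Principle (GHP) answers the question:
\begin{center}
\textit{How large, and how small, can $u^m/\Phi_1$ be as $t\to T^-$?}
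\end{center}
For $m>m_s$, DiBenedetto-Kwong-Vespri \cite{DKV} proved that $u^m/\Phi_1\asymp(T-t)^{\frac m{1-m}}$. For $m\le m_s$ this fails in star-shaped domains, and Bonforte-Figalli \cite[Section 8.6]{BF} obtained, for $t\ge\frac23T$,
\begin{equation}\label{BF}
\kb\,(T-t)^{\frac m{1-m}+\frac{p-2m+1}{1-m}\frac{p-1-m}{p-p_c}}\le\frac{u^m(t,x)}{\Phi_1(x)}\le\ka\,(T-t)^{\frac m{1-m}-\frac1{1-m}\frac{p-1-m}{p-p_c}} .
\end{equation}
Since $p_c\ge1+m$, the exponent on the left is larger than $\frac N2+1$ and the one on the right is at most $-1$. For $m=m_s$, a remark in \cite{BF} also states the separable rate with an arbitrarily small loss in the power.

\smallskip\noindent\textbf{The critical case. }For $m=m_s$ the equation is the Yamabe flow. Solutions that concentrate at a logarithmic rate were found by Galaktionov-King \cite{GK} in the ball and by Sire-Wei-Zheng \cite{SWZ} in general domains. Jin-Xiong \cite{JX2} showed that every solution below the two-bubble energy threshold converges in relative error either to a separable solution or to one bubble of radius $\asymp|\log(T-t)|^{-\frac1{N-2}}$. For higher energies, Jin-Xiong-Zhou \cite{JXZ} have recently proved \L ojasiewicz-Simon inequalities near several bubbles. We know of no sharp rate valid for all data.

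\smallskip\noindent\textbf{The subcritical case. }For $m<m_s$ the expected model is a self-similar solution of the second kind, found by King \cite{K} and established by Peletier-Zhang \cite{PZ}. Their result reads: \textit{for $0<m<m_s$ there is a unique $\beta_*=\beta_*(m,N)$ such that, with $\alpha_*=\frac{1-2\beta_*}{1-m}$, the equation has a smooth positive solution on $(-\infty,0)\times\RR^N$ of the form}
\begin{equation}\label{King}
U(t,x)=(-t)^{\alpha_*}\,\mathsf U\big(|x|/(-t)^{\beta_*}\big),\qquad \mathsf U(r)\asymp(1+r)^{-\frac{N-2}m}.
\end{equation}
\textit{Moreover $0<\beta_*<\frac12$.} Galaktionov-Peletier \cite{GP} proved that \eqref{King} describes the extinction of radial solutions on $\RR^N$ with fast decay. For general solutions of \eqref{CDP} we know of no improvement on \eqref{BF}.

\smallskip\noindent\textbf{Main results. }We say that $u$ satisfies the \emph{GHP with radius $\R(t)$} if there are $\ka,\kb>0$, which may depend on $u$, such that for all $t\in[\frac23T,T)$ and $x\in\Omega$
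\begin{equation}\label{GHP}
\kb\,\R(t)^{N-2}\left(\frac{T-t}{\R(t)^2}\right)^{\frac m{1-m}}\le\frac{u^m(t,x)}{\Phi_1(x)}\le\ka\left(\frac{T-t}{\R(t)^2}\right)^{\frac m{1-m}}.
\end{equation}
The right-hand side is the height of a bump of radius $\R(t)$ that vanishes at time $T$, and the left-hand side is the size of its tail at unit distance. We set $L(t):=1+\log\frac T{T-t}$.

\begin{thm}[Optimal Global Harnack Principle]\label{thm.main}
There is $m_\sharp\in(0,m_s)$, depending only on $N$, such that the following holds for every smooth bounded domain $\Omega$ and every solution $u$ of \eqref{CDP}.
\begin{enumerate}[label=(\roman*),leftmargin=22pt]
\item If $m_\sharp<m<m_s$, then \eqref{GHP} holds with $\R(t)=(T-t)^{\beta_*}$, that is,
\[
\kb\,(T-t)^{m\alpha_*+(N-2)\beta_*}\le\frac{u^m(t,x)}{\Phi_1(x)}\le\ka\,(T-t)^{m\alpha_*}.
\]
\item If $m=m_s$, then \eqref{GHP} holds with $\R(t)=L(t)^{-\frac1{N-2}}$, that is,
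\[
\kb\,(T-t)^{\frac{N-2}4}L(t)^{-\frac12}\le\frac{u^m(t,x)}{\Phi_1(x)}\le\ka\,(T-t)^{\frac{N-2}4}L(t)^{\frac12}.
\]
\end{enumerate}
\end{thm}

\begin{thm}[The whole subcritical range]\label{thm.all}
For every $m\in(0,m_s)$ there is $\beta'\in(0,\frac12)$, depending only on $m$ and $N$, such that every solution satisfies \eqref{GHP} with $\R(t)=(T-t)^{\beta'}$. In particular, the exponent of $T-t$ is positive in the upper bound and smaller than $\frac N2-1$ in the lower bound.
\end{thm}

\begin{thm}[Optimality of the anomalous exponents]\label{thm.opt}
Let $m\in(0,m_s)$, let $u$ be a radial solution in $\Omega=B_1$, and let $|x_0|=\frac12$. Then
\[
\liminf_{t\to T^-}\frac{u^m(t,0)}{(T-t)^{m\alpha_*}}>0\qquad\mbox{and}\qquad
\liminf_{t\to T^-}\frac{u^m(t,x_0)}{(T-t)^{m\alpha_*+(N-2)\beta_*}}<\infty .
\]
\end{thm}

\begin{rem}[What is sharp and what remains open]
\begin{enumerate}[label=(\roman*),leftmargin=22pt]
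\item None of the four bounds of Theorem \ref{thm.main} can be improved by more than a constant factor. For $m<m_s$ this is Theorem \ref{thm.opt}. For $m=m_s$ both bounds are attained by the one-bubble solutions of \cite[Theorem 1.1]{JX2}.
\item As a consequence we get the boundary Harnack inequality $\sup_\Omega u^m/\Phi_1\le C\,\R(t)^{2-N}\inf_\Omega u^m/\Phi_1$. At $m=m_s$ its constant grows only like $|\log(T-t)|$.
\item We expect Theorem \ref{thm.main}(i) to hold for all $m\in(0,m_s)$, but we do not prove this. For $m\le m_\sharp$ we only show that the best exponent in Theorem \ref{thm.all} lies in $[\beta_*,\frac12)$. Our proof uses compactness, so $m_\sharp$ and the constants are not explicit, unlike the constants in \cite{BF}.
\end{enumerate}
\end{rem}

\noindent\textbf{Ideas of the proof. }We work with the potential $h=(-\Delta)^{-1}u$, as in Pierre \cite{P}, Bonforte-V\'azquez \cite{BV} and \cite{BF}. We measure its smallest length scale by moving spheres. This idea goes back to Ye's Harnack inequality for the Yamabe flow \cite{Y}, see also del Pino-S\'aez \cite{dPS} and Li-Zhu \cite{LZ}. Inversions are not symmetries when $m<m_s$, so we use them only in a blow-up limit with $m\to m_s$. They show that a solution which concentrates too fast is close to a bubble at its smallest scale. We then follow this bubble backwards in time by a modulation argument, in the spirit of \cite{JX2}. We assume nothing on the rest of the solution. By the convexity of the equation for $h$, it acts on the bubble as a nonnegative source, and such a source can only slow concentration down.

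\smallskip\noindent\textbf{Plan of the paper. }Section \ref{sec.dual} presents the dual equation. Section \ref{sec.bdry} reduces the GHP to an interior upper bound. Section \ref{sec.local} studies the flow close to a self-similar solution, and Section \ref{sec.grad} proves the main gradient estimate. The three theorems are proved in Section \ref{sec.proofs}.

\section{The dual equation}\label{sec.dual}
From now on $m\le m_s$, and we write
\[
v=u^m,\qquad \sigma=T-t,\qquad t_0=T/3,\qquad \nu=\tfrac{2m}{1-m},\qquad d(x)=\mathrm{dist}(x,\partial\Omega)\asymp\Phi_1(x).
\]
Constants may depend on the solution, except in Sections \ref{sec.local} and \ref{sec.grad}. We take the following facts from \cite[Sections 3, 7 and 8]{BF}. Solutions are smooth and positive in $(0,T)\times\Omega$ and continuous up to $\partial\Omega$. The Green function is bounded below by $c\,\Phi_1(x)\Phi_1(y)$. Finally,
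\begin{equation}\label{known}
u_t\le\frac u{(1-m)t},\qquad\qquad c\int_\Omega u(t)\Phi_1\le\sigma^{\frac1{1-m}}\le C\|u(t)\|_{L^{p_c}(\Omega)},
\end{equation}
the first inequality being that of B\'enilan-Crandall.

The potential $h(t)=(-\Delta)^{-1}u(t)=\int_t^Tv$ solves
\begin{equation}\label{DE}\tag{DE}
h_t=-(-\Delta h)^m .
\end{equation}
By the first inequality in \eqref{known},
\begin{equation}\label{hv}
c\,\frac{h(t,x)}\sigma\le v(t,x)\le C\,\frac{h(t-\sigma,x)}\sigma\qquad\mbox{for }t\ge\tfrac23T .
\end{equation}
For $t\ge t_0$ the functions $h(t)$ are bounded in $C^{1,1/2}(\overline\Omega)$, and $h(t)\ge c\,\Phi_1\int u(t)\Phi_1$. Hence for each $t_1<T$
\begin{equation}\label{early}
|\nabla\log h|\le C(t_1)/d\qquad\mbox{in }[t_0,t_1]\times\Omega .
\end{equation}

Smooth superharmonic sub- and supersolutions of \eqref{DE} obey the comparison principle, by the usual first contact argument. Adding a time-independent harmonic function to a solution gives a solution. When $m=m_s$, so does the Kelvin transform
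\[
h_{z,\lambda}(y)=\Big(\frac\lambda{|y-z|}\Big)^{N-2}h(y^*),\qquad y^*=z+\lambda^2\frac{y-z}{|y-z|^2}.
\]
If $h$ and $H$ solve \eqref{DE}, with $u=-\Delta h$ and $U=-\Delta H>0$, the concavity of $u\mapsto u^m$ gives
\begin{equation}\label{convex}
(\partial_t-mU^{m-1}\Delta)(h-H)=U^m+mU^{m-1}(u-U)-u^m\ge0 .
\end{equation}

\begin{lem}[Local averages]\label{lem.avg}
Let $h\ge0$ solve \eqref{DE} in $B_{2r}(x_0)$. There is $I(t)\asymp\fint_{B_r(x_0)}h(t)$ with $|\frac{d}{dt}I^{1-m}|\le Cr^{-2m}$, the constants depending only on $N$. In particular, if $B_{2r}(x_0)\subset\Omega$, the potential of a solution of \eqref{CDP} satisfies
\begin{equation}\label{life}
\fint_{B_r(x_0)}h(t)\le C\sigma^{\frac1{1-m}}r^{-\nu}.
\end{equation}
\end{lem}
\begin{proof}
Fix $0\le\chi\in C_c^\infty(B_2)$, positive on $\overline B_1$, with $\int\chi=1$, and let $I(t)=\int h(t,x_0+ry)\chi(y)\,dy$. Since $h$ is superharmonic, $\fint_{B_{2r}}h\le\fint_{B_r}h\le CI$. By Jensen's inequality,
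\[
0\le-I'=\int u^m\chi\le\Big(-r^{-2}\int h\,\Delta\chi\Big)^m\le C(r^{-2}I)^m .
\]
Integrating over $[t,T]$ gives \eqref{life}.
\end{proof}

\section{Reflections close to the boundary}\label{sec.bdry}
Boundary estimates by reflection go back to de Figueiredo-Lions-Nussbaum \cite{dFLN}, and were used for $m=m_s$ by Jin-Xiong \cite{JX1}. When $m<m_s$ and $\Omega$ is not convex, we localize the reflection by adding a harmonic function.

\begin{lem}[Almost monotonicity]\label{lem.refl}
There are $\omega_0,c,C>0$ with the following property. Let $E(\omega)=Ce^{-c/\sqrt\omega}$ if $m<m_s$, and $E=0$ if $m=m_s$. If $d(x)\le\omega\le\omega_0$, $|e|=1$, $|e-\nabla d(x)|\le\omega$ and $0<s\le\omega$, then
\[
h(t,x)\le2h(t,x+se)+E(\omega)\qquad\mbox{for all }t\in[t_0,T).
\]
\end{lem}
\begin{proof}
Take coordinates with $x=0$ and $e=e_N$. By Hopf's lemma, in a neighbourhood of $x$ of fixed size $h(t_0)$ increases in all directions close to $e$. In particular, short segments that start in $\Omega$ in such a direction stay in $\Omega$.

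Let $m<m_s$. There is $K\ge1$, depending only on $\Omega$, such that the face $\{|y'|_\infty\le\sqrt\omega,\ y_N=-K\omega\}$ lies outside $\overline\Omega$. Set
\[
\mathcal C=\{y\in\Omega:\ |y'|_\infty<\sqrt\omega,\ -K\omega<y_N<s/2\},\qquad \bar y=(y',s-y_N).
\]
Then $h(t_0,y)\le h(t_0,\bar y)$ in $\mathcal C$. With $k=(K\omega)^{-1}$ and $k'=k/\sqrt{N-1}$, the function
\[
\Xi(y)=2\sup h(t_0)\,\cos(ky_N)\sum_{i<N}\frac{\cosh(k'y_i)}{\cosh(k'\sqrt\omega)}
\]
is harmonic and positive in $\mathcal C$, and $\Xi\ge\sup h(t_0)\ge h$ where $|y'|_\infty=\sqrt\omega$. By comparison, $h(t,y)\le h(t,\bar y)+\Xi(y)$ in $\mathcal C$. We conclude by taking $y=0$.

Let $m=m_s$, and let $\Omega$ have exterior balls of radius $2r_0$. Put $z=-r_0e$ and $\lambda^2=r_0(r_0+s)$. For small $\omega$ the cap $\Omega\cap B_\lambda(z)$ lies within distance $C\sqrt\omega$ of $x$, and there $h(t_0,y)\le h(t_0,y^*)\le h_{z,\lambda}(t_0,y)$. By comparison, $h\le h_{z,\lambda}$ in the cap at all later times. At $y=0$ this reads $h(t,0)\le(1+s/r_0)^{\frac{N-2}2}h(t,se)$.
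\end{proof}

We set $\omega(t)=\omega_0L(t)^{-3}$ if $m<m_s$, and $\omega(t)=\omega_0$ if $m=m_s$.

\begin{prop}[Reduction to an interior bound]\label{prop.red}
Let $\R(t)=\sigma^\beta$ with $\beta>0$ if $m<m_s$, and $\R(t)=L(t)^{-\frac1{N-2}}$ if $m=m_s$. Assume that
\begin{equation}\label{hup}
h(t,x)\le C\,d(x)\,\sigma^{\frac1{1-m}}\R(t)^{-\nu}
\end{equation}
whenever $t\ge\frac23T$ and $d(x)\ge\omega(t)$. Then \eqref{GHP} holds.
\end{prop}
\begin{proof}
\step1{The upper bound}Fix $t\ge\frac23T$ and let $\omega=\omega(t)$, so that $E(\omega)\le C\sigma^{\frac1{1-m}}$. Let $d(x)\le\omega$. The points $x+se$ of Lemma \ref{lem.refl} fill a set of measure at least $c\,\omega^{2N-1}$. Averaging over it and using $\int h\le C\int u\Phi_1$ and \eqref{known}, we get
\[
h(t,x)\le h(t-\sigma,x)\le C\omega^{1-2N}\sigma^{\frac1{1-m}}.
\]
By \eqref{hv}, both $h(t)$ and $-\Delta h(t)=v^{1/m}$ are bounded in $\{d\le\omega\}$ by $M=C\omega^{-C}\sigma^{\frac1{1-m}}$. Comparison with $M(2d/\omega-d^2/\omega^2)$ gives $h(t)\le2Md/\omega$ in this strip. As $\omega^{-C-1}\le C\R^{-\nu}$, inequality \eqref{hup} holds in all of $\Omega$. It is trivial for $t\in[t_0,\frac23T]$. Now \eqref{hv} gives the upper bound in \eqref{GHP}.

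\step2{The lower bound}Since $p_c-1\ge m$, the upper bound implies $u^{p_c-1}\le C(\sigma/\R^2)^{\frac{p_c-1}{1-m}}\Phi_1$. By \eqref{known},
\[
\sigma^{\frac N2}\le C\int_\Omega u^{p_c}\le C\Big(\frac\sigma{\R^2}\Big)^{\frac N2-\frac1{1-m}}\int_\Omega u\,\Phi_1 .
\]
Thus $\int u\Phi_1\ge c\,\sigma^{\frac1{1-m}}\R^{N-2-\nu}$. We conclude since $v\ge ch/\sigma\ge c\,\sigma^{-1}\Phi_1\int u\Phi_1$.
\end{proof}

\section{The flow close to a self-similar solution}\label{sec.local}
In this section $m\le m_s$ is close to $m_s$, and all constants depend only on $N$. We put $\beta=\beta_*$ if $m<m_s$ and $\beta=0$ if $m=m_s$, and
\[
a=\frac{1-2m\beta}{1-m},\qquad\theta=\frac\beta a .
\]

\subsection{The profile and the linearized operator}
The function $H(t,x)=(-t)^ag(|x|/(-t)^\beta)$ solves \eqref{DE} when
\[
-\Delta g=\vv^{1/m},\qquad\vv:=ag-\beta rg' .
\]
For $m<m_s$ we take for $H$ the potential of \eqref{King}. For $m=m_s$ we take the bubble $g_s=c_N(1+r^2)^{-\frac{N-2}2}$, and we call the corresponding solution $H_s$. By scaling, we normalize $g(0)=c_N$.

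\begin{lem}\label{lem.prof}
As $m\to m_s$ we have $\beta\to0$, $g\to g_s$ in $C^\infty_{\rm loc}(\RR^N)$, and $rg'/g\to rg_s'/g_s$ uniformly. Moreover $g\asymp\vv\asymp(1+r)^{2-N}$ and $|D^kg|\le C(1+r)^{-k}g$ for $k=1,2$.
\end{lem}
\begin{proof}
For $w(s)=e^{\nu s}g(e^s)$ and $b=N-2-2\nu$, the profile equation becomes
\[
w''+bw'-\nu(N-2-\nu)w+\Big(\frac w{1-m}-\beta w'\Big)_+^{1/m}=0 .
\]
Regard $\beta$ as a free parameter. The origin is a saddle with eigenvalues $\nu$ and $\nu+2-N$. For $m=m_s$ we have $b=0$, and if also $\beta=0$ then $g_s$ gives a homoclinic orbit. For $b=0$ and $\beta\ne0$, the energy of the unperturbed equation has derivative
\[
w'\Big[\Big(\frac w{1-m}\Big)^{1/m}-\Big(\frac w{1-m}-\beta w'\Big)_+^{1/m}\Big],
\]
which has the sign of $\beta$. Hence the unstable and stable manifolds meet $\{w'=0,\ w>0\}$ in opposite orders for small positive and small negative $\beta$. By continuity, as $m\to m_s$ there are values $\beta\to0$ with a homoclinic orbit that converges to the unperturbed one. This orbit gives a solution of the form \eqref{King}, so $\beta=\beta_*$ by uniqueness. Along the two local invariant manifolds, $w'/w$ differs from the corresponding eigenvalue by $O(w^{1/m-1})$, uniformly in $m$. Together with the equation, this gives the stated bounds.
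\end{proof}

Write a solution of \eqref{DE} as $H+(-t)^a\vv(y)f(s,y)$, with $t=-e^{-s}$ and $y=x/(-t)^\beta$. Since $-H_t=(-t)^{a-1}\vv$ solves the linearized equation, \eqref{convex} becomes
\begin{equation}\label{lin}
f_s-\A f-f=\mathcal N\ge0,\qquad \A f:=m\vv^{-1-\frac1m}\,\mathrm{div}(\vv^2\nabla f)-\beta y\cdot\nabla f .
\end{equation}
Here $\mathcal N\le C|\Delta(\vv f)|^2$ on $\overline B_2$ if $f$ is small in $C^2(\overline B_2)$. Let $B(r)=\frac\beta m\int_0^r\varrho\,\vv^{\frac1m-1}d\varrho$, which is bounded. The operator $\A$ is symmetric for the probability measure $d\pi=c\,\vv^{1+\frac1m}e^{-B}dy$, and its Dirichlet form is $cm\int|\nabla f|^2\vv^2e^{-B}dy$. We use its Friedrichs extension and put $P_s=e^{s(\A+1)}$, so that $\|P_s\|_{q\to q}\le e^s$ for $1\le q\le\infty$. The symbols $\|\cdot\|_q$ and $\langle\cdot,\cdot\rangle$ refer to $\pi$.

Time translations, space translations and the scaling $H\mapsto\lambda^{-\nu}H(t,x/\lambda)$ give $N+2$ orthogonal eigenfunctions of $-\A$:
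\[
1,\qquad\partial_ig/\vv,\qquad\psi:=-(\nu g+rg')/\vv,\qquad\mbox{with eigenvalues }\ 0,\ \ 1-\beta,\ \ 1 .
\]
They are bounded, and their gradients are bounded by $C/(1+r)$. Let $\Pi$ be the orthogonal projection onto their span. At $m=m_s$ we have $\psi=2m_s\frac{r^2-1}{r^2+1}$. So, by Lemma \ref{lem.prof}, there is $c_0>0$ such that
\begin{equation}\label{psi}
\psi\ge c_0\quad\mbox{for }|y|\ge2 .
\end{equation}

\begin{lem}[Spectral gap]\label{lem.gap}
We have $\|(I-\Pi)P_sf\|_1\le Ce^{-s}\|f\|_1$ for all $s\ge1$.
\end{lem}
\begin{proof}
We lift to $\mathbb S^N$ by stereographic projection. By Lemma \ref{lem.prof}, the density of the Dirichlet form with respect to the round one is bounded above and below, and the density of $\pi$ is bounded above. Both converge to positive constants as $m\to m_s$, locally uniformly away from the pole. Hence the form domain is $H^1(\mathbb S^N)$ and the Sobolev inequality holds uniformly in $m$. This gives $\|P_1\|_{1\to2}\le C$, see \cite[Section 2.4]{D}.

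At $m=m_s$ we have $\A=\frac1N\Delta_{\mathbb S^N}$, and $-\A$ has exactly $N+2$ eigenvalues below $2+\frac2N$. By Rellich's theorem and the lower semicontinuity of the form, for $m$ close to $m_s$ at most $N+2$ eigenvalues lie below $2$. So $-\A\ge2$ on the range of $I-\Pi$, and the claim follows.
\end{proof}

\subsection{Frames}
Let $h$ be the potential of a solution of \eqref{CDP}, extended by zero outside $\Omega$. A \emph{frame} is a quadruple $F=(t_F,z,q,\ell)$ with $t_F\in(0,T)$, $z\in\Omega$ and $q,\ell>0$. It defines the rescaled solution of \eqref{DE}
\[
h^F(t,y)=q^{-1}h\big(t_F+\tau(1+t),\,z+\ell y\big),\qquad\tau=q^{1-m}\ell^{2m}.
\]
For $s\le0$ and $\xi=(\xi_0,\xi_1,\xi')\in\RR^{N+2}$ we define the shifted and the modulated frames
\[
F^s=\big(t_F+\tau(1-e^{-s}),\,z,\,qe^{-as},\,\ell e^{-\beta s}\big),\qquad F_\xi=\big(t_F,\,z+\ell\xi',\,qe^{\xi_0},\,\ell e^{\xi_1}\big).
\]
With $\Psi=\max\{\psi,c_0\}$, we set
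\[
\mathring f_F=\frac{h^F(-1,\cdot)-g}{\vv},\qquad f_F=\min\{\mathring f_F,\Psi\},\qquad\delta(F)=\|f_F\|_1,\qquad\kk(F)=\log\ell-\theta\log q .
\]
The function $s\mapsto\mathring f_{F^s}$ solves \eqref{lin} at the points corresponding to $\Omega$. The truncation $f_F$ is uniformly bounded, and $\kk(F^s)=\kk(F)$. We call $F$ \emph{centred} if $\Pi f_F=0$. Finally, let
\[
\e_\xi=(\xi_0g-\xi_1rg'-\xi'\cdot\nabla g)/\vv .
\]
From $g=(1-m)(1-\beta\psi)\vv$ we see that $\xi\mapsto\e_\xi$ is an isomorphism onto the range of $\Pi$, with $\|\e_\xi\|_1\asymp|\xi|$, and that
\begin{equation}\label{kmod}
\langle\e_\xi,\psi\rangle=c_1(\xi_1-\theta\xi_0)=c_1\big(\kk(F_\xi)-\kk(F)\big),\qquad c_1=a(1-m)\|\psi\|_2^2 .
\end{equation}

\begin{lem}[Change of frame]\label{lem.mod}
If $|\xi|$ and $\delta(F)$ are small, then
\[
\big|\delta(F_\xi)-\|f_F-\e_\xi\|_1\big|+\big\|\Pi f_{F_\xi}-\Pi f_F+\e_\xi\big\|_1\le C|\xi|\big(|\xi|+\delta(F)\big).
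\]
Moreover, there is $\xi$ with $|\xi|\le C\delta(F)$ such that $F_\xi$ is centred.
\end{lem}
\begin{proof}
Let $\tilde y=e^{-\xi_1}(y-\xi')$. By Lemma \ref{lem.prof}, uniformly in $y$,
\[
\mathring f_{F_\xi}(\tilde y)=\big(1+O(|\xi|)\big)\big(\mathring f_F(y)-\e_\xi(y)+O(|\xi|^2)\big).
\]
The change of variables $y\mapsto\tilde y$ multiplies $\pi$ by $1+O(|\xi|)$, and changes $\Psi$ and the $N+2$ eigenfunctions by $O(|\xi|)$. Where $\mathring f_F\le c_0/2$ both truncations are inactive, so $f_{F_\xi}(\tilde y)=f_F-\e_\xi+O(|\xi||f_F|+|\xi|^2)$. The remaining set has measure at most $2\delta(F)/c_0$, and on it $f_{F_\xi}(\tilde y)-f_F(y)=O(|\xi|)$. This proves the estimate. The last claim follows from Brouwer's theorem, applied to the map $\e_\xi\mapsto\e_\xi+\Pi f_{F_\xi}$ on the ball $|\xi|\le C\delta(F)$.
\end{proof}

\subsection{The far field slows concentration down}
The quantity $\kk$ is constant along the self-similar solution. The next result says that, up to a corrector and a boundary error, it increases along any solution that is locally close to it.

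\begin{prop}[One step backwards in time]\label{prop.step}
There are $S\ge1$ and $\varepsilon_1,\gamma,c,C>0$ with the following property. Let $F$ be a centred frame with $t_{F^{-S}}>0$, and set
\[
\eta=\big(\ell/d(z)\big)^{N-2},\qquad\bar\delta=\sup_{-S\le s\le0}\delta(F^s).
\]
Assume that $\eta$, $\bar\delta$ and $\sup_{-S\le s\le0}\|\mathring f_{F^s}\|_{C^{3N+8}(B_3)}$ are at most $\varepsilon_1$. Then there is a centred frame $F'=(F^{-S})_\xi$, with $|\xi|\le C\bar\delta$, such that
\begin{equation}\label{lyap}
\big(\kk(F)-\gamma\delta(F)\big)-\big(\kk(F')-\gamma\delta(F')\big)\ge c\,\bar\delta-C\eta .
\end{equation}
\end{prop}
\begin{proof}
Fix $S\ge1$ so that the constant $Ce^{-S}$ of Lemma \ref{lem.gap} is at most $\frac14$. We write $f(s)=f_{F^s}$ and $\mathring f(s)=\mathring f_{F^s}$.

\step1{A supersolution on the whole space}Let $D=e^{-S}d(z)/\ell$, so that $\mathring f$ solves \eqref{lin} in $[-S,0]\times\overline B_D$. Define
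\[
\tilde f=\min\big\{\mathring f+C_1\eta\,e^{as}/\vv,\ \Psi\big\}\quad\mbox{in }B_D,\qquad\tilde f=\psi\quad\mbox{outside }B_D .
\]
The added term corresponds to adding a constant to $h$, so it solves $f_s=\A f+f$. Since $h\ge0$ and $g,\vv\le C\eta$ near $\partial B_D$, we can fix $C_1$ so that $\tilde f=\psi$ near $\partial B_D$. In $B_3$ the truncation is inactive. For $|y|>2$ we have $\Psi=\psi$, which is a stationary solution of $f_s=\A f+f$, and a minimum of supersolutions is a supersolution. Therefore
\[
\mathfrak n:=(\tilde f_s-\A\tilde f-\tilde f)\,d\pi\,ds
\]
is a nonnegative measure on $(-S,0)\times\RR^N$, with bounded support. Let $\Sigma$ be its total mass. Since $\int\vv^{1/m}dy\le C$ and $\pi(\RR^N\setminus B_D)\le CD^{-N}$, we have $\|\tilde f(s)-f(s)\|_1\le C\eta$. By interpolation,
\[
\|\mathring f\|_{C^2(\overline B_2)}\le C\|\mathring f\|_{L^1(B_3)}^{3/4}\|\mathring f\|_{C^{3N+8}(B_3)}^{1/4}\le C\bar\delta^{3/4},\qquad\mbox{so that}\qquad\mathfrak n\big(\{|y|\le2\}\big)\le C\bar\delta^{3/2}.
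\]
The function $\tilde f-\psi$ is Lipschitz with bounded support, so we may test its equation with any smooth function. Testing with $P_{s-s'}\zeta$, where $s'$ is the time variable, $\zeta\in C_c^\infty$ and $|\zeta|\le1$, gives
\begin{equation}\label{duh}
\|f(s)-P_{s+S}f(-S)\|_1\le C(\Sigma+\eta)\qquad\mbox{for }s\in[-S,0].
\end{equation}
Testing with $\psi$ and using \eqref{psi} gives
\begin{equation}\label{drift}
\langle f(0)-f(-S),\psi\rangle\ge\int\psi\,d\mathfrak n-C\eta\ge c_0\Sigma-C(\bar\delta^{3/2}+\eta).
\end{equation}

\step2{Modulation}Let $F'=(F^{-S})_\xi$ be the centred frame given by Lemma \ref{lem.mod}, and write $\delta=\delta(F)$, $\delta'=\delta(F')$. The same lemma gives
\[
\|f(-S)-\e_\xi\|_1\le\delta'+C\bar\delta^2,\qquad\|\Pi f(-S)-\e_\xi\|_1\le C\bar\delta^2 .
\]
Recall that $\Pi f(0)=0$, and that the eigenvalues of $P_S$ on the range of $\Pi$ are at least $1$. Applying $\Pi$ and $I-\Pi$ to \eqref{duh} at $s=0$, we obtain
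\begin{equation}\label{contr}
|\xi|\le C(\Sigma+\eta+\bar\delta^2),\qquad\delta\le\tfrac14\delta'+C_2(\Sigma+\eta+\bar\delta^2).
\end{equation}
Using \eqref{duh} again, $\bar\delta\le C(\delta'+|\xi|+\Sigma+\eta+\bar\delta^2)$. For small $\varepsilon_1$ this gives $\bar\delta\le C(\delta'+\Sigma+\eta)$. Next, \eqref{kmod} and \eqref{drift} give
\[
\kk(F)-\kk(F')\ge c_2\Sigma-C(\bar\delta^{3/2}+\eta),\qquad c_2=c_0/c_1 .
\]
Choose $\gamma$ with $\gamma C_2\le c_2/2$. By \eqref{contr}, the left-hand side of \eqref{lyap} is at least
\[
\tfrac34\gamma\delta'+\tfrac12c_2\Sigma-C(\bar\delta^{3/2}+\eta)\ge2c\,\bar\delta-C(\bar\delta^{3/2}+\eta).
\]
This proves \eqref{lyap} if $\varepsilon_1$ is small.
\end{proof}

\section{A gradient estimate up to the extinction time}\label{sec.grad}
Let $\Lambda(q)=q^\theta$ if $m<m_s$, and $\Lambda(q)=(1+\log_+\frac1q)^{-\frac1{N-2}}$ if $m=m_s$. Set
\[
\rr(x,q)=\min\{d(x),\ \Lambda(q)\,d(x)^{-3}\}.
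\]

\begin{thm}[Gradient estimate]\label{thm.grad}
There is $m_\sharp<m_s$, depending only on $N$, such that for $m\in(m_\sharp,m_s]$, every domain and every solution of \eqref{CDP},
\[
\sup_{[t_0,T)\times\Omega}\ \rr\big(x,h(t,x)\big)\,|\nabla\log h(t,x)|<\infty .
\]
\end{thm}

\subsection{Moving spheres}
A function $w>0$ satisfies the \emph{reflection inequality} for the sphere $(z,\lambda)$ if $w\ge w_{z,\lambda}$ outside $B_\lambda(z)$, or equivalently $w\le w_{z,\lambda}$ in $B_\lambda(z)\setminus\{z\}$. Given $x\ne y$ and $\lambda>0$, there is exactly one $z$ with $x\in B_\lambda(z)$ and $y=x^*$. For this $z$,
\[
w_{z,\lambda}(y)=\Theta\big(|x-y|/\lambda\big)\,w(x),\qquad\Theta(r):=e^{-(N-2)\,\mathrm{arcsinh}(r/2)} .
\]
So the reflection inequality holds for all spheres of radius $\lambda$ if and only if
\begin{equation}\label{TP}
w(y)\ge\Theta\big(|x-y|/\lambda\big)\,w(x)\qquad\mbox{for all }x,y\in\RR^N .
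\end{equation}
Letting $y\to x$ in \eqref{TP} gives $|\nabla\log w|\le\frac{N-2}{2\lambda}$. We call the sphere $(z,\lambda)$ \emph{strict} for $w\in C^1(\RR^N)$ if
\[
w>w_{z,\lambda}\ \mbox{ outside }\overline B_\lambda(z),\qquad\partial_r(w-w_{z,\lambda})>0\ \mbox{ on }\partial B_\lambda(z),\qquad\liminf_{|y|\to\infty}|y|^{N-2}w(y)>\lambda^{N-2}w(z).
\]
Every sphere is strict for a positive constant, while $(0,1)$ is not strict for $g_s$.

\begin{lem}[Strictness is stable]\label{lem.open}
Let $(z,\lambda)$ be strict for $w$, and let $(z_j,\lambda_j)\to(z,\lambda)$. Let $w_j\ge0$ be superharmonic in $B_{D_j}$, with $D_j\to\infty$ and $w_j\to w$ in $C^1_{\rm loc}$. Assume that $R_j/D_j\to0$, or that $R_j=D_j=\infty$. Then, for large $j$, $w_j\ge(w_j)_{z_j,\lambda_j}$ on $\{\lambda_j\le|y-z_j|\le R_j\}$.
\end{lem}
\begin{proof}
Fix $r>\lambda$ so large that $r^{N-2}\min_{\partial B_r(z)}w>\lambda^{N-2}\max_{\overline B_{\lambda^2/r}(z)}w$. For $|y-z_j|\le r$ the claim follows from the $C^1$ convergence. For $r\le|y-z_j|\le R_j$ it follows from the choice of $r$ and from the bound
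\[
w_j(y)\ge r^{N-2}\Big(\min_{\partial B_r(z_j)}w_j\Big)\Big(|y-z_j|^{2-N}-(D_j/2)^{2-N}\Big),
\]
which is given by the maximum principle.
\end{proof}

\begin{lem}[Rigidity for the critical flow]\label{lem.rigid}
Let $m=m_s$, and let $\hh>0$ be a smooth solution of \eqref{DE} on $J\times\RR^N$ with $-\Delta\hh>0$, where the interval $J$ is unbounded below.
\begin{enumerate}[label=(\roman*),leftmargin=22pt]
\item The reflection inequality for a given sphere is preserved forward in time.
\item Let $\hh(t)$ satisfy \eqref{TP} for all $t\in J$. If $(z,\lambda)$ is not strict for $\hh(t_*)$, then $\hh(t,x)=c(t)\,g_s((x-z)/\lambda)$ for all $t\le t_*$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), compare $\hh$ with the solution $\hh_{z,\lambda}+\varepsilon|x-z|^{2-N}$ in $B_\lambda(z)\setminus\{z\}$, and let $\varepsilon\to0$.

For (ii), the function $W=\hh_{z,\lambda}-\hh\ge0$ solves a linear equation $W_t=\mathsf a\,\Delta W$, which is locally uniformly parabolic in $\overline B_\lambda(z)\setminus\{z\}$. Suppose that $W(t')\not\equiv0$ for some $t'<t_*$. The strong maximum principle and Hopf's lemma give the first two conditions of strictness for all $t>t'$. To get the third, fix $t''\in(t',t_*)$ and let
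\[
\zeta=t-t''+K(|x-z|^2-r^2).
\]
Choose $K$ so that $\zeta_t<m(-\Delta\hh)^{m-1}\Delta\zeta$ on $[t'',t_*]\times\overline B_{\lambda/2}(z)$, and then $r<\lambda/2$ with $Kr^2<t_*-t''$. For small $\varepsilon$, $\hh+\varepsilon\zeta$ is a subsolution in $[t'',t_*]\times B_r(z)$, and it lies below $\hh_{z,\lambda}$ on the parabolic boundary. As in (i), $W\ge\varepsilon\zeta$. Hence $\liminf_{x\to z}W(t_*,x)>0$, so the sphere is strict at time $t_*$, contrary to the assumption.

Therefore $W\equiv0$ for $t\le t_*$. So equality holds in \eqref{TP} at every pair $(x,x^*)$ with $0<|x-z|<\lambda$. Differentiating \eqref{TP} in $x$ at such a pair gives
\[
\nabla\log\hh(t,x)=-(N-2)\frac{x-z}{\lambda^2+|x-z|^2}.
\]
This proves the claim in $B_\lambda(z)$, and $W\equiv0$ extends it to $\RR^N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.grad}}
Assume that the theorem is false. Then there are exponents $m_j\le m_s$ with $m_j\to m_s$, domains $\Omega_j$, and solutions $h_j$ for which the supremum is infinite. We usually omit the index $j$, and we pass to subsequences freely. If $m_j=m_s$ we replace $\Lambda$ by the comparable function $(j+\log_+\frac1q)^{-\frac1{N-2}}$. Then in all cases
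\begin{equation}\label{slow}
0\le\frac{d\log\Lambda}{d\log q}\le\epsilon_j,\qquad\epsilon_j\to0 .
\end{equation}

\step1{Choice of the scale}Call a pair $(z,q)$ \emph{admissible} if $d(z)>\omega_0$ or $E(d(z))\ge\frac14c_Nq$, with $\omega_0$ and $E$ as in Lemma \ref{lem.refl}. If $m=m_s$, this means $d(z)>\omega_0$. If $m<m_s$ and $q$ is small, it implies $d(z)\ge c_j|\log q|^{-2}$. Since $\sup h(t)\to0$, we can fix $t_1\in[\frac23T,T)$ such that every admissible pair with $c_Nq\le2\sup h(t_1)$ satisfies
\begin{equation}\label{adm}
q\le1,\qquad\rr(z,q)=\frac{\Lambda(q)}{d(z)^3},\qquad\frac{\rr(z,q)}{d(z)}\le\begin{cases}q^{\theta/2}&\mbox{if }m<m_s,\\ \omega_0^{-4}\Lambda(q)&\mbox{if }m=m_s.\end{cases}
\end{equation}
For $0<\mu\le\frac1{2j}$, consider the following property at time $t$:
\begin{equation}\label{Pmu}\tag{$P_\mu$}
h(t,y)\ge\Theta\big(|x-y|/\lambda\big)\,h(t,x)\quad\mbox{for all }x\in\Omega\mbox{ and }|y-x|\le j\lambda,\quad\mbox{where }\lambda=\mu\,\rr(x,h(t,x)).
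\end{equation}
It becomes weaker as $\mu$ decreases. Let $\mu(t)$ be the largest $\mu$ for which it holds on $[t_0,t]$. By \eqref{early}, $\mu(t)>0$ for $t<T$. Since \eqref{Pmu} implies $|\nabla\log h|\le\frac{N-2}{2\lambda}$, our assumption forces $\mu(t)\to0$ as $t\to T$.

We can therefore find $\mu=\mu_j$ and $t_j\in(t_1,T)$ such that \eqref{Pmu} holds on $[t_0,t_j]$, while $(P_{(1+1/j)\mu})$ fails at time $t_j$. \emph{Once $h_j$ and $t_1$ are fixed, $\mu_j$ can be taken as small as we wish.} We require $\mu_j\le j^{-2}$. The further smallness conditions used below depend only on $j$, $h_j$ and $t_1$. For a frame $F$ we define
\[
\rho(F)=\log\frac{\ell}{\mu\,\rr(z,q)} .
\]

\step2{Compactness}Consider frames $F=F^{(j)}$ such that $t_F\in[t_1,t_j]$, $\rho(F)\to-\log\lambda$ with $\lambda\in(0,\infty)$, and $|\log h^F(-1,\cdot)|\le C$ at some point of $B_1$. \emph{We claim that $h^F(-1,\cdot)$ converges in $C^1_{\rm loc}$ to a positive function. If this function is not constant, then $h^F\to\hh$ in $C^\infty_{\rm loc}((-\infty,-1]\times\RR^N)$, where $\hh$ is as in Lemma \ref{lem.rigid} and satisfies \eqref{TP} with radius $\lambda$ at all times.}

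Indeed, $\ell\le C\mu\,d(z)$ and $q\le C\sup h(t_0)$. So for small $\mu_j$ we have $\tau/t_0\to0$, and the rescaled domains exhaust $(-\infty,-1]\times\RR^N$. By \eqref{Pmu} and \eqref{slow}, on any compact set and for large $j$,
\[
|\nabla\log h^F|\le C\exp\big(\epsilon_j|\log h^F|\big).
\]
Thus a bound on $|\log h^F|$ at one point gives a bound on every ball at the same time. Since $h^F$ decreases in time, Lemma \ref{lem.avg} extends these bounds to earlier times.

Let $u^F=-\Delta h^F$ and $v^F=(u^F)^m$. By \eqref{known}, $\partial_tu^F\le o(1)u^F$. Hence $v^F(t)\le2h^F(t-1)$ is locally bounded, and elliptic estimates give the $C^1_{\rm loc}$ convergence at $t=-1$. A nonconstant positive limit is not harmonic, so $\int_{B_R}v^F(-1)\ge c>0$ for some $R$. Since $\Delta v^F=\partial_tu^F\le o(1)$, the mean value inequality bounds $v^F(-1)$ from below on every ball. The bound extends to earlier times because $\partial_tu^F\le o(1)u^F$. The equation for $u^F$ is thus locally uniformly parabolic, and the convergence is smooth. Finally, \eqref{Pmu} and \eqref{slow} give \eqref{TP} in the limit. This proves the claim.

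Call $F$ \emph{$\varepsilon$-critical} if $t_F\in[t_1,t_j]$ and $\delta(F)+|\rho(F)|\le\varepsilon$. For a sequence of $o(1)$-critical frames the claim applies, with $\lambda=1$ and $\hh(-1)=g_s$. By Lemma \ref{lem.rigid}(ii), $\hh=c(t)g_s$, and \eqref{DE} determines $c(t)$. Hence
\begin{equation}\label{close}
F\mbox{ is $o(1)$-critical}\quad\Longrightarrow\quad h^F\to H_s\ \mbox{ in }C^\infty_{\rm loc}\big((-\infty,-1]\times\RR^N\big).
\end{equation}

\step3{The first frame}Let $(x_j,y_j)$ be a pair at which $(P_{(1+1/j)\mu})$ fails at time $t_j$. Take the frame with $t_F=t_j$, $z=x_j$, $q=h(t_j,x_j)$ and $\rho(F)=0$. Then $h^F(-1)$ is superharmonic in $B_{1/\mu}$. It violates the reflection inequality for a sphere $(z_j,1+\frac1j)$ with $|z_j|\le2$, at a point within distance $2j+2$ of $z_j$. By Lemma \ref{lem.open}, the limit sphere $(\bar z,1)$ is not strict for the limit function, which is therefore not constant. By Step 2 and Lemma \ref{lem.rigid}(ii), this function is a multiple of $g_s(\cdot-\bar z)$.

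A bounded modulation of $z$ and $q$ changes $\rho$ by $o(1)$. After such a modulation and an application of Lemma \ref{lem.mod}, we obtain centred $o(1)$-critical frames $F_0$.

\step4{Following the bubble backwards}Fix $K$ with $g_s(K)\le\frac18c_N$, and a small $\varepsilon'\le\varepsilon_1$ depending only on $N$. By \eqref{close} there is $\varepsilon_0\in(0,\varepsilon')$ with the following property. For large $j$, every centred $\varepsilon_0$-critical frame $F$ satisfies the assumptions of Proposition \ref{prop.step} with $\varepsilon'$ in place of $\varepsilon_1$, and both $h^F(-1)$ and $h^{F'}(-1)$ are $C\varepsilon'$-close to $g_s$ in $C^1(\overline B_K)$. Also $\delta(F')+|\rho(F')|\le C\varepsilon'$, by \eqref{slow} and because $\beta\to0$.

This closeness has two consequences. First, at time $t_{F'}\ge t_0$ we have $|\nabla\log h|\ge c/(\mu d)$ at some point. For small $\mu_j$, \eqref{early} then forces $t_{F'}>t_1$. Second, in both frames $h\ge\frac34c_Nq$ at $z$, and $h\le\frac14c_Nq$ on $\partial B_{K\ell}(z)$. If $d(z)\le\omega_0$, we apply Lemma \ref{lem.refl} with $\omega=d(z)$ and $s=K\ell$. It follows that $(z,q)$ is admissible, so \eqref{adm} holds for both frames.

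Define $F_{k+1}=F_k'$ as long as $F_k$ is $\varepsilon_0$-critical, and use the subscript $k$ for the quantities attached to $F_k$. Since $2q_k\le q_{k+1}\le1$, the process stops at a first index $n=n_j$ with
\begin{equation}\label{exit}
\varepsilon_0<\delta_n+|\rho_n|\le C\varepsilon' .
\end{equation}
By \eqref{close} and induction, $F_k$ is $o(1)$-critical for each fixed $k$. Hence $n_j\to\infty$. By construction,
\begin{equation}\label{move}
|z_{k+1}-z_k|\le C\ell_k\bar\delta_k,\qquad|\log(\ell_{k+1}/\ell_k)|\le C\bar\delta_k+\beta S .
\end{equation}
In particular, $|\log d(z_{k+1})-\log d(z_k)|\le C\mu\bar\delta_k$. We now rewrite \eqref{lyap} in terms of $\rho$, using \eqref{adm}.

If $m<m_s$, then $\rho=\kk+3\log d(z)-\log\mu$ and $\eta_k\le C(\mu q_k^{\theta/2})^{N-2}$. The $q_k$ grow geometrically, so $\sum_k\eta_k\le1/j$ for small $\mu_j$.

If $m=m_s$, then $\rho=\kk-\log\Lambda(q)+3\log d(z)-\log\mu$. In this case
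\[
\log\Lambda(q_{k+1})-\log\Lambda(q_k)\ge c\,\Lambda(q_k)^{N-2},\qquad\eta_k\le C\big(\mu\,\omega_0^{-4}\Lambda(q_k)\big)^{N-2}.
\]
So for small $\mu_j$ the term $C\eta_k$ in \eqref{lyap} is absorbed by the increment of $\log\Lambda$.

In both cases we sum \eqref{lyap} and use $\delta_0+|\rho_0|\to0$. We obtain, uniformly in $k\le n$,
\begin{equation}\label{sum}
\rho_k+\frac c2\sum_{l<k}\bar\delta_l\le\gamma\delta_k+o(1).
\end{equation}
By \eqref{exit}, the sum $\sum_{l<n}\bar\delta_l$ is bounded independently of $j$.

\step5{Conclusion}We pass to the limit in the variables of the last frame $F_n$. For each fixed $i\ge0$, the frame $F_{n-i}$ has bounded parameters in these variables, and Step 2 applies to it. Denote the limits of its parameters by $(t^{[i]},z^{[i]},q^{[i]},\ell^{[i]})$, and define $\delta^{[i]}$, $\bar\delta^{[i]}$, $\rho^{[i]}$ in the same way. A diagonal argument gives a solution $\hh$ as in Lemma \ref{lem.rigid}, defined up to each time $t^{[i]}$. It satisfies \eqref{TP} with $\lambda=e^{-\rho^{[0]}}$, and by \eqref{slow} we have $\rho^{[i]}=\log(\ell^{[i]}/\lambda)$.

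By Step 4, $\sum_{i\ge1}\bar\delta^{[i]}<\infty$. Hence $\delta^{[i]}\to0$ as $i\to\infty$, and \eqref{move} gives $z^{[i]}\to z_\infty$ and $\ell^{[i]}\to\ell_\infty>0$. By \eqref{sum}, $\ell_\infty\le\lambda$. The functions $\log\hh(t)$ are uniformly Lipschitz, so $\delta^{[i]}\to0$ implies
\[
\hh(t^{[i]},\cdot)/q^{[i]}\longrightarrow g_s\big((\cdot-z_\infty)/\ell_\infty\big)\qquad\mbox{locally uniformly}.
\]

Suppose that $(z_\infty,\lambda)$ is strict for $\hh(-1)$. By Lemma \ref{lem.open}, $\hh(-1)$ satisfies the reflection inequality for a sphere $(z_\infty,\lambda')$ with $\lambda'>\lambda$. By Lemma \ref{lem.rigid}(i), so does $\hh(t^{[i]})$, and hence so does the limit bubble. Comparing the two sides at infinity gives $\lambda'\le\ell_\infty\le\lambda$, which is absurd.

So the sphere is not strict, and Lemma \ref{lem.rigid}(ii) gives
\[
\hh(-1,y)=e^{\xi_0}g_s\big(e^{-\xi_1}(y-\xi')\big)\qquad\mbox{with }e^{\xi_1}=\lambda .
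\]
Here $|\xi|\le C\varepsilon'$, because $\hh(-1)$ is $C\varepsilon'$-close to $g_s$ on $B_K$. Thus $f_{F_n}$ converges boundedly to a function of the form $\e_\xi+O(|\xi|^2)$. The frames $F_n$ are centred, so $|\xi|\le C|\xi|^2$, and therefore $\xi=0$. This gives $\delta^{[0]}=\rho^{[0]}=0$, in contradiction with \eqref{exit}.\qed

\section{The Global Harnack Principle and its optimality}\label{sec.proofs}
\subsection{Proof of Theorem \ref{thm.main}}
By Proposition \ref{prop.red}, it is enough to prove \eqref{hup} where $d(x)\ge\omega(t)$. Let $q=h(t,x)$. By Theorem \ref{thm.grad} there is a small $c>0$ such that $h(t)\ge q/2$ on the ball of radius $c\,\rr(x,q)$ around $x$. Then \eqref{life} gives
\begin{equation}\label{key}
q^{1-m}\,\rr(x,q)^{2m}\le C\sigma .
\end{equation}

Let $m<m_s$. Since $1-m+2m\theta=1/a$, \eqref{key} implies that
\[
\mbox{either}\qquad q\le C\sigma^{\frac1{1-m}}d(x)^{-\nu}\qquad\mbox{or}\qquad q\le C\sigma^a\,d(x)^{6ma}.
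\]
We have $\sigma^a=\sigma^{\frac1{1-m}}\R^{-\nu}$. In the first case, \eqref{hup} follows from $d(x)\ge\omega_0L(t)^{-3}$. In the second case it follows from $6ma\ge1$. This holds after increasing $m_\sharp$, because $6ma\to\frac32(N-2)$ as $m\to m_s$.

Let $m=m_s$. Now $d(x)\ge\omega_0$, so \eqref{key} reads $q\le C\sigma^{\frac1{1-m}}\Lambda(q)^{-\nu}$. If $q\le\sigma^{\frac1{1-m}}$, then \eqref{hup} is clear. Otherwise $\Lambda(q)\ge\Lambda(\sigma^{\frac1{1-m}})\ge c\,\R(t)$, and \eqref{hup} follows again.\qed

\subsection{Proof of Theorem \ref{thm.all}}
Bounded local weak solutions are H\"older continuous, with an exponent $\gamma_0\in(0,1)$ that depends only on $m$ and $N$, see Chen-DiBenedetto \cite{CD} and \cite[Appendix B]{DGV}. In its scale invariant form, the interior estimate gives
\[
|u(t,x)-u(t',x)|\le C\big(|t-t'|^{1/2}/d(x)\big)^{\gamma_0}\qquad\mbox{for }t,t'\in[\tfrac23T,T].
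\]
Taking $t'=T$ and integrating $u^m$ in time, we get $h(t,x)\le C\,d(x)^{-m\gamma_0}\sigma^{1+m\gamma_0/2}$. Where $d(x)\ge\omega(t)$ this implies $h\le C\,d(x)\,\sigma^{1+m\gamma_0/4}$. This is \eqref{hup} with $\R=\sigma^{\beta'}$ and $\beta'=\frac12-\frac18(1-m)\gamma_0$. Proposition \ref{prop.red} concludes the proof.\qed

\subsection{Proof of Theorem \ref{thm.opt}}
Let $\R=\sigma^{\beta_*}$ and $a=1+m\alpha_*$. With $U$ as in \eqref{King}, consider
\[
U_\lambda(t,x)=\lambda^{-\frac2{1-m}}U(t-T,x/\lambda),\qquad V=U_\lambda^m\asymp\sigma^{a-1}(1+|x|/\R)^{2-N},\qquad H=\int_t^TV .
\]

\step1{Intersection comparison}We have $v(t_0)\in C^1(\overline B_1)$, see \cite[Section 7]{BF}, and $v(t_0)\ge c\,d$. Also $V(t_0)\to0$ in $C^1(\overline B_1)$ as $\lambda\to\infty$. So we can fix $\lambda$ such that $u(t_0)-U_\lambda(t_0)$ changes sign exactly once in $r=|x|$. The difference $u-U_\lambda$ is negative near $r=1$ at all times. By Sturm's theorem \cite{A,CP}, its number of sign changes does not increase in time.

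This number cannot drop to zero. Otherwise the strong maximum principle gives $u(t')<U_\lambda(t')$ on $\overline B_1$ at some $t'<T$. Then $u(t')\le U_\lambda(t'+\varepsilon)$ for some $\varepsilon>0$, and $u$ would vanish before $T$. Hence, for every $t\in[t_0,T)$, we have $u\ge U_\lambda$ on a ball around the origin and $u\le U_\lambda$ outside it. In particular $v(t,0)\ge V(t,0)$, which is the first claim.

\step2{The tail}Suppose that the second limit is infinite. Then $v(t,x_0)>V(t,x_0)$ for all $t$ close to $T$. By Step 1 and the strong maximum principle, $v>V$ on $[t_1,T)\times\overline B_{1/2}$ for some $t_1<T$. On this set $h-H>0$. By \eqref{convex}, $\mathcal L(h-H)\ge0$, where
\[
\mathcal L=\partial_t-A\Delta,\qquad A=mU_\lambda^{m-1}\asymp\sigma^{-1}\R^2(1+|x|/\R)^{\frac{(N-2)(1-m)}m}\ge\sigma^{-1}\R^{-2}|x|^4 .
\]
Let $Z=V-b(t)(1-|x|^2)$ with $b=K\sigma^{a-1}\R^{N-2}$, where $K$ is so large that $Z\le0$ on $\partial B_{1/2}$. Since $\mathcal LV=0$,
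\[
\mathcal LZ\le b\,(C\sigma^{-1}-2NA).
\]
This is negative for $|x|\ge C\R^{1/2}$. For $|x|\le C\R^{1/2}$ and $t_1$ close to $T$, we have $b\le C\R^{\frac{N-2}2}V\le V/2$. So $\mathcal LZ\le C\sigma^{-1}\R^{\frac{N-2}2}Z$ wherever $Z>0$.

The coefficient $\sigma^{-1}\R^{\frac{N-2}2}$ is integrable up to $T$. Hence the maximum principle gives $h-H\ge cZ$ on $[t_1,T)\times B_{1/2}$ for some $c>0$. In particular $h\ge c\,\sigma^{a-1}$ on $B_{\R}$. But \eqref{life} gives $\fint_{B_\R}h\le C\sigma^a$, a contradiction as $t\to T^-$.\qed

\end{document}
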